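\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsubsection}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Fitt}{Fitt}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\bW}{\mathbf W}
\newcommand{\bV}{\mathbf V}
\newcommand{\bp}{\mathbf p}
\newcommand{\sW}{{}^sW}
\newcommand{\WF}{\mathbb W}
\newcommand{\RZ}{\mathcal{RZ}}
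\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}

\title[Rapoport-Zink spaces over an arbitrary base]{Rapoport-Zink spaces of $(G,\mu)$-displays over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group over $\Z_p$ and $\mu$ a minuscule cocharacter. We study $(G,\mu)$-displays with a quasi-isogeny to a framing object that varies in a family. The base need not be Noetherian, and the Newton polygon may jump. For a family of local Shimura data, we show that this functor is representable if and only if the multiplicity of the slope $-1$ in the adjoint isocrystal is locally constant. It is then a formally smooth, ind-projective ind-scheme. If Witt vectors are replaced by sheared Witt vectors, the functor is representable for every family. The case of a constant family contains the conjecture of B\"ultel and Pappas.
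\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Rapoport-Zink space classifies $p$-divisible groups with a quasi-isogeny to a given one, the framing object. A framing object over $\bar{\mathbb F}_p$ leads to the formal schemes of \cite{RZ}, which are integral models of local Shimura varieties. The framing object can also move in a family. For the universal $p$-divisible group over a modular variety, one gets the space that carries all the Hecke correspondences at $p$. In both situations the space is built by parametrizing kernels of isogenies, and there are no such kernels for a general reductive group.

Let $G$ be a reductive group over $\Z_p$ and $\mu$ a minuscule cocharacter defined over $W(k_0)$, with $k_0$ a finite field. B\"ultel and Pappas \cite{BP} replace $p$-divisible groups by $(G,\mu)$-displays, and isocrystals by $G$-isodisplays. To an element $b\in G(W(\bar k_0))\mu^\sigma(p)$ they attach a functor ${\rm RZ}_{G,\mu,b}$. They conjecture that it is a formally smooth formal scheme if $-1$ is not a slope of $\Ad(b)$ \cite[Conjecture 4.2.1]{BP}. Their main theorem \cite[Theorem 5.1.3]{BP} proves this on Noetherian test rings, for data of Hodge type whose standard isocrystal has no slope $0$.

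In this paper we extend that theorem to families of framing objects, for all $(G,\mu)$, all $p$ and all $p$-nilpotent test rings. Let $S$ be a quasi-compact and quasi-separated $W(k_0)$-scheme, and let $\N$ be a $G$-isodisplay over $\bar S=S\otimes\Fp$. We do not assume that $\N$ comes from a display. For a $p$-nilpotent ring $R$ over $S$, put
\[
\RZ_\N(R)=\{(\D,\rho)\mid \D \text{ a $(G,\mu)$-display over $R$},\ \rho:\D[1/p]\xrightarrow{\sim}\N_{R/p}\}.
\]
Thus we consider all base changes of the morphism from displays to isodisplays, whereas \cite{BP} considers its fiber over a point. When the Newton polygon of $\N$ jumps, one should not expect a formal scheme. Already over the modular curve, infinitely many Hecke curves pass through a supersingular point. We use the following notion instead.

\begin{definition}\label{def:sip}
A functor $\mathcal M$ on $p$-nilpotent rings over $S$ is \emph{smooth ind-projective of relative dimension $r$} if it is the union of closed subfunctors $Z_1\subset Z_2\subset\cdots$ with the following properties.
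\begin{itemize}
\item Each $Z_j$ is a proper $S$-scheme of finite presentation with a relatively ample line bundle.
\item Zariski locally on $Z_j$, the formal completion of $\mathcal M$ along $Z_j$ is the completion of a smooth $S$-scheme of relative dimension $r$ along a finitely presented closed subscheme.
\end{itemize}
\end{definition}

Put $d=\dim G/P_\mu$. For $s\in\bar S$ let $m(s)$ be the multiplicity of the slope $-1$ in the adjoint isocrystal of $\N_s$. Our results are the following.
\begin{itemize}
\item If $m$ is locally constant, for example zero, then $\RZ_\N$ is smooth ind-projective of relative dimension $d-m$. If all fibers are non-empty and $m$ is not locally constant, then $\RZ_\N$ is not representable (Theorem \ref{mainW}).
\item The obstruction disappears when $W$ is replaced by the sheared Witt vectors. The resulting functor is smooth ind-projective of relative dimension $d$ for \emph{every} family, and it agrees with $\RZ_\N$ when $m=0$ (Theorem \ref{mainS}).
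\end{itemize}
It follows that the locus where a $G$-quasi-isogeny of adjoint nilpotent displays is an isomorphism is closed and of finite presentation (Corollary \ref{corlocus}). For constant $\N$ we obtain the conjecture of \cite{BP}. In that case the slope condition affects only the dimension (Corollary \ref{corconst}).

The proof starts from the points with values in perfect rings, which form a closed subspace of a twisted Witt vector affine Grassmannian. We show that $\RZ_\N\otimes\Fp$ is recovered from this subspace through the fibers of Frobenius, and that these fibers are finite and flat. This presents the functor as a colimit of schemes, but the transition maps are not closed immersions. Two further arguments are needed to correct this. The first is a rigidity statement over valuation rings for non-constant isodisplays (Proposition \ref{rigid}). The second is a uniform form of descent along finite maps (Lemma \ref{uniform}). It replaces Noetherian approximation, which is not available because an isodisplay need not be defined over a ring of finite type.

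Let us compare with earlier work. For $G=\GL_h$ and $\N$ attached to a formal $p$-divisible group over $S$, ind-representability follows from the method of \cite{RZ} and the theory of displays \cite{Zink}. For a constant framing object, Daniels \cite{Daniels} treats the EL case on all test rings. Bartling and Hoff \cite{BH} treat $\GL_h$ without using $p$-divisible groups, and they show that the locus where a quasi-isogeny of nilpotent displays is an isogeny is closed and finitely presented. Other constructions for Hodge and abelian type are in \cite{Kim,HP,PR}. For general $G$, the complete local rings of integral local Shimura varieties were obtained by Bartling \cite{Bartling} and Ito \cite{Ito}. Lee and Madapusi have announced a study of quasi-isogenies between the prismatic objects of \cite{GM}; see \cite[Remark 2.6.9]{CS}. We have not seen that work, and it may overlap with our results for framing objects that come from displays.

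Our geometric input is the work of Zhu \cite{Zhu} and Bhatt-Scholze \cite{BS}. The graded description of the display group is due to Lau \cite{Lau}. Operators of the type studied in \S\ref{ss:kernel} are familiar from \cite{Zink}, \cite{Dr1} and \cite{BH}. Sheared Witt vectors and sheared displays come from work of Drinfeld, Lau, and Bhatt-Kanaev-Mathew-Vologodsky-Zhang; see \cite{Dr2,HL}. Hoff and Lau \cite{HL} prove that, for $\GL_h$, sheared displays classify all $p$-divisible groups. We use only the defining formula of the sheared Witt vectors and prove the properties that we need.

Section 2 collects facts on the two kinds of Witt vectors. Section 3 treats displays and the action of the Frobenius kernel of the display group. In Section 4 we define the Rapoport-Zink stacks and establish their basic properties. The main theorems are stated and proved in Section 5. The appendix contains two lemmas from commutative algebra.

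\section{Preliminaries}

Throughout, $p$ is any prime, and $G$ is a connected reductive group scheme over $\Z_p$ of relative dimension $n$ with Lie algebra $\fg$. The cocharacter $\mu$ of $G_{W(k_0)}$ is minuscule, so $d$ is the multiplicity of its weight $-1$ on $\fg$. We write $\sigma$ for the Frobenius of $W(k_0)$. All test rings are $p$-nilpotent. A \emph{thickening} is a surjection of rings with nilpotent kernel.

Suppose that $pR=0$. We write $R^{(i)}$ for the ring $R$, regarded as an $R$-algebra by $x\mapsto x^{p^i}$, so that $R_\perf=\varinjlim R^{(i)}$. Put $J_R=\ker(R\to R^{(1)})$. The ring $R$ is \emph{semiperfect} if $R\to R^{(1)}$ is surjective. For an ideal $I$, we write $I^{[p^i]}$ for the ideal generated by the $p^i$-th powers of its elements.

\subsection{Covers}

A \emph{cover} is a finite composite of faithfully flat syntomic maps and of maps $R\to R[t_\alpha^{1/p^\infty}]/(t_\alpha-r_\alpha)$, where $(r_\alpha)$ is a family of elements of $R$. Unless we say otherwise, the words ``stack'' and ``locally'' refer to the topology generated by covers and Zariski coverings.

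\begin{lemma}\label{covers}
a) Every ring has a cover $R'$ with $R'/p$ semiperfect.

b) If $R'\to R$ is a thickening, every cover of $R$ is refined by the reduction of a cover of $R'$.

c) A torsor under a finite locally free group scheme is a cover.

d) Let $O$ be a valuation ring with algebraically closed fraction field. Every cover of a non-zero quotient of $O$ has a section.
\end{lemma}

\begin{proof}
For (a), adjoin roots of all elements. Extractions of roots lift along any surjection, and syntomic algebras lift Zariski locally \cite[Tag 00T0]{St}. This gives (b). Part (c) holds because finite locally free group schemes are syntomic. For (d) it suffices, by the same lifting, to find a section of an fppf cover of $O$. The ring $O$ is henselian, so such a cover is refined by a finite flat one \cite[17.16.2]{EGA}. This has a point over the fraction field, and hence over $O$.
\end{proof}

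\subsection{Witt vectors and sheared Witt vectors}

\subsubsection{}
Let $\hat W(R)\subset W(R)$ be the ideal of Witt vectors whose entries are nilpotent and almost all zero. It is stable under $F$ and $V$. Put
\[
Q(R)=W(R)/\hat W(R),\qquad \sW(R)=W(R)\times_{Q(R)}\varprojlim\nolimits_F Q(R).
\]
We use $\sW$ as a presheaf, since we will stackify later. There is an exact sequence
\begin{equation}\label{sWseq}
0\to\hat W(R)\to\sW(R)\to\varprojlim\nolimits_FQ(R)\to0.
\end{equation}
Define $u\in W(\Z_p)$ by $V(u)=p-[p]$. It maps to $1$ in $W(\Fp)$, so it is a unit. The operator $\tilde V(x)=V(ux)$ satisfies $\tilde VF=p-[p]$ and $F\tilde V=p-[p^p]$. Hence it commutes with $F$ on $Q(R)$ and acts on $\sW(R)$.

We treat two cases together. In the \emph{Witt case}, $(\bW,\bV)=(W,V)$. In the \emph{sheared case}, $(\bW,\bV)=(\sW,\tilde V)$. With $\bp=F\bV(1)$ we have
\begin{equation}\label{FV}
F\bV(y)=\bp y,\qquad x\bV(y)=\bV(F(x)y).
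\end{equation}
If $R$ is a $W(k_0)$-algebra, then so is $\bW(R)$, by the Cartier map and the bijectivity of $\sigma$. If $pR=0$, then $F$ is induced by the Frobenius of $R$, we have $\bp=p=\bV F$, and we write $V$ for $\bV$. If $R$ is perfect, then $\sW(R)=W(R)$.

Call an ideal $\fa\subset R$ \emph{small} if $pa=a^p=0$ for all $a\in\fa$. Every thickening is a finite composite of surjections whose kernels are small and of square zero. Let $\bW(\fa)$ denote $W(\fa)$ in the Witt case and $\hat W(\fa)$ in the sheared case.

\begin{lemma}\label{small}
a) If $\fa$ is small, then $W(\fa)$ is a nil ideal which is killed by $F$, by $p$ and by $VW(R)$. Thus $\bW(\fa)$ is an $R$-module, with $aV(x)=V(a^px)$.

b) If $\fa$ is small or nilpotent, then $\bW(R)\to\bW(R/\fa)$ is surjective with kernel $\bW(\fa)$, and it is bijective after inverting $p$.

c) The functor $\bW$ commutes with fiber products of thickenings $R_1\to R\leftarrow R_2$.
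\end{lemma}

\begin{proof}
Let $\fa$ be small and $a\in\fa$. Then $F[a]=0$. Also $p[a]=0$, because $[a](x_0,x_1,\ldots)=(ax_0,a^px_1,\ldots)$. So $F$ and $p$ kill every $x=\sum V^i[a_i]$ in $W(\fa)$. It follows that $xV(y)=V(F(x)y)=0$, and $x^{p+1}=0$ since $x^p\in VW(R)$. This proves (a). The kernel of the surjection $Q(R)\to Q(R/\fa)$ is killed by $F$. Hence $\varprojlim_FQ$ is unchanged on dividing by a small or nilpotent ideal. Now (b) and (c) follow from (\ref{sWseq}) and the corresponding facts for $W$ and $\hat W$.
\end{proof}

\begin{lemma}\label{semiperfect}
Let $R$ be semiperfect. Put $R^\flat=\varprojlim_FR$ and $D=\varinjlim\bW(R^{(i)})$.

a) We have $\varprojlim_F\bW(R)=W(R^\flat)$, and this ring maps onto $\bW(R)$.

b) The ring $D$ is $p$-torsion free, and $F$ is bijective on it. The map $D\to W(R_\perf)$ is surjective. Its kernel $\fk$ is an ideal of $D[1/p]$, and the pair $(D[1/p],\fk)$ is henselian.
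\end{lemma}

\begin{proof}
The equality in (a) is immediate from the definitions. The surjectivity holds because $F$ is surjective on $W(R)$ and on $\hat W(R)$.

The operator $V$ is injective on $W(R)$ and on $Q(R)$, with cokernels $R$ and $R_{\rm red}$. Since Frobenius is injective on $R_{\rm red}$, it follows that $V$ is injective on $\bW(R)$ with cokernel $R$. The transition maps defining $D$ are given by $F$. So $F$ is bijective on $D$, the map $p=VF$ is injective, and $D/p=R_\perf$. This implies $\fk=p\fk$.

By (a), $D$ is a quotient of the $p$-adically complete ring $W(R^\flat)$. Hence $D\to W(R_\perf)$ is surjective, and $(D,pD)$ and $(D,\fk)$ are henselian. Finally, whether a pair is henselian depends only on the ideal, viewed as a ring without unit \cite[Tag 09XI]{St}.
\end{proof}

\section{$(G,\mu)$-displays}

\subsection{The display group}

\subsubsection{}\label{graded}
For $c\in\Z$ and $y\in\bW(R)$ put
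\[
(y',y'')=\begin{cases}(y,\ \bp^cFy)& c\geq0,\\ (\bV(\bp^{-c-1}y),\ y)&c<0.\end{cases}
\]
We call $y$ the \emph{parameter} of this pair, and we let $\bW^\oplus_c(R)\subset\bW(R)^2$ be the group of all these pairs. By (\ref{FV}), $\bW^\oplus(R)=\bigoplus_c\bW^\oplus_c(R)$ is a graded $W(k_0)$-algebra.

Grade the coordinate ring $\mathcal O_G$ of $G_{W(k_0)}$ by giving $f$ degree $c$ if $f(\mu(z)g\mu(z)^{-1})=z^cf(g)$. Let $H(R)$ be the set of graded $W(k_0)$-algebra maps $h:\mathcal O_G\to\bW^\oplus(R)$. Write $h(f)=(f(h'),f^\sigma(h''))$ for homogeneous $f$. Then $h\mapsto(h',h'')$ identifies $H(R)$ with a subgroup of $G(\bW(R))^2$, and in $G(\bW(R)[1/p])$ we have
\begin{equation}\label{divfrob}
h''=\mu^\sigma(p)F(h')\mu^\sigma(p)^{-1}.
\end{equation}
In the Witt case, $h\mapsto h'$ identifies $H$ with the group $H^\mu$ of \cite{BP}, and $h''$ is the divided Frobenius $\Phi_{G,\mu}(h')$; see \cite[Remark 6.3.4]{Lau}.

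Fix a basis $e_1,\ldots,e_n$ of $\fg_{W(k_0)}$ such that $e_j$ has weight $c_j$, with the $d$ vectors of weight $-1$ listed last. Lift the dual basis to homogeneous elements $f_j$, of degree $c_j$, in the augmentation ideal $\mathfrak e\subset\mathcal O_G$. For a small ideal $\fa\subset R$, let $K(\fa)$ and $H(\fa)$ be the kernels of
\[
G(\bW(R))\to G(\bW(R/\fa)),\qquad H(R)\to H(R/\fa).
\]
The \emph{coordinates} of $\gamma\in K(\fa)$ are the $f_j(\gamma)$. The coordinates of $h\in H(\fa)$ are the parameters of the $h(f_j)$.

\begin{lemma}\label{coords}
a) The two reduction maps above are surjective.

b) Coordinates give bijections $K(\fa)\cong\bW(\fa)^n$ and $H(\fa)\cong\bW(\fa)^n$.

c) Let $pR=0$, and let $\fn\subset\bW(\fa)$ be a $V$-stable ideal with $\fn\cdot\bW(\fa)=0$. An element of $K(\fa)$ or $H(\fa)$ with coordinates in $\fn$ is central, and multiplication by it is given by adding coordinates.
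\end{lemma}

\begin{proof}
The ring maps in question are surjective with nil kernels, and $\mathcal O_G$ is finitely presented. So for (a) it suffices to lift along ideals of square zero, which are graded in the case of $H$. A lift exists because $G$ is smooth, and the degree-preserving part of a lift is again a ring map. Part (b) holds because $\mathcal O_G/\mathfrak e^N=W(k_0)[f_1,\ldots,f_n]/(f_1,\ldots,f_n)^N$ for all $N$. Part (c) holds because the coproduct of $f\in\mathfrak e$ lies in $f\otimes1+1\otimes f+\mathfrak e\otimes\mathfrak e$.
\end{proof}

\subsection{Displays and isodisplays}

\subsubsection{}\label{defdisp}
The stack $\B$ of \emph{displays} is the stack associated to
\[
R\mapsto[G(\bW(R))/H(R)],\qquad U\cdot h=h'^{-1}Uh''.
\]
In the Witt case this is the stack $\B(G,\mu)$ of \cite{BP}. Indeed, the latter is an fpqc stack whose objects are \'etale locally given by elements $U$ \cite[\S3.2]{BP}.

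On $\Fp$-algebras, the stack $\I$ of \emph{isodisplays} is associated to the action $b\cdot g=g^{-1}bF(g)$ of $G(\bW(R)[1/p])$ on itself. In the Witt case we stackify here for the fpqc topology, so as to include all the $G$-isodisplays of \cite[\S3.3]{BP}. An object of $\B$ or $\I$ is \emph{banal} if it is given by an element $U$ or $b$. By (\ref{divfrob}), the rules $U\mapsto U\mu^\sigma(p)$ and $h\mapsto h'$ define a functor $\B(R)\to\I(R/p)$. We denote it by $\D\mapsto\D[1/p]$.

The projection $\sW\to W$ turns sheared isodisplays into Witt isodisplays. It also gives a compatible functor on displays, by
\[
U\mapsto U\mu^\sigma(u),\qquad (h',h'')\mapsto(h',\ \mu^\sigma(u)^{-1}h''\mu^\sigma(u)).
\]

\begin{lemma}\label{homog}
a) For a thickening $R'\to R$, every object of $\B(R)$ lifts locally on $R'$.

b) For thickenings $R_1\to R\leftarrow R_2$ we have $\B(R_1\times_RR_2)\cong\B(R_1)\times_{\B(R)}\B(R_2)$.

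c) For a thickening $R'\to R$ of $\Fp$-algebras we have $\I(R')\cong\I(R)$.
\end{lemma}

\begin{proof}
Before stackification, (a) and (b) follow from Lemmas \ref{small} (c) and \ref{coords} (a). They pass to $\B$ by Lemma \ref{covers} (b), since flat base change and stackification both commute with fiber products. Pullback by Frobenius is isomorphic to the identity of $\I$, because $b\cdot b=F(b)$ in the notation for the action above. A power of the Frobenius of $R'$ factors through $R$, so (c) follows.
\end{proof}

\subsection{The action of the Frobenius kernel}\label{ss:kernel}

\subsubsection{}\label{linear}
Let $pR=0$ and $U\in G(\bW(R))$. Let $M$ be the matrix of $\Ad(U)$ from the basis $(\sigma e_j)$ to the basis $(e_j)$. For $y\in\bW(R)^n$, form $y'$ and $y''$ as in \ref{graded}, using the degree $c_j$ in the $j$-th entry. Put
\[
\ell(y)=y'-My''.
\]
Let $\fa$ be small. Write $y=(y_+,y_-)$, where $y_-$ consists of the last $d$ entries. On $\bW(\fa)^n$, Lemma \ref{small} gives
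\begin{equation}\label{ell}
\ell(y_+,y_-)=(y_+-A_+y_-,\ Vy_--Ay_-).
\end{equation}
Here $A_+$ and the square matrix $A$ form the last $d$ columns of the image of $M$ in $\GL_n(R)$.

The group $H(\fa)$ acts on $K(\fa)$ by the rule $(\gamma*h)U=(\gamma U)\cdot h$, that is,
\[
\gamma*h=h'^{-1}\,\gamma\,Uh''U^{-1}.
\]
Suppose that the coordinates $y$ of $h$ lie in an ideal $\fn$ as in Lemma \ref{coords} (c). Then $h$ acts on the coordinates of $\gamma$ as translation by $-\ell(y)$.

Let $\WF$ be the kernel of $F$ on the group scheme $W$ over $\Fp$, so that $\WF(B)=W(J_B)$. The quotient $\WF_N=\WF/V^N\WF$ is finite of order $p^N$. The \emph{stable rank} of a $d\times d$ matrix $A$ over a field is the rank of $AA^{(p)}\cdots A^{(p^{d-1})}$, where $A^{(p)}$ has as entries the $p$-th powers of those of $A$.

\begin{lemma}\label{smith}
Let $\kappa$ be an algebraically closed field of characteristic $p$.

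a) For $U\in G(W(\kappa))$, the stable rank of $A$ is the multiplicity of the slope $-1$ of $\Ad(U\mu^\sigma(p))\circ F$.

b) Let $A$ be any $d\times d$ matrix over $\kappa$ of stable rank $m$. After composing on both sides with automorphisms of $\WF^d$ that preserve all $V^N\WF^d$, the operator $V-A$ becomes $\diag(V^{a_1},\ldots,V^{a_d})$, with $\sum a_j=d-m$.
\end{lemma}

\begin{proof}
The semilinear operator $p\Ad(U\mu^\sigma(p))\circ F$ has the integral matrix $M\diag(p^{c_j+1})$. The multiplicity of its slope $0$ is the stable rank of its reduction, and this equals the stable rank of $A$.

For $\theta\in\GL_d(\kappa)$ we have $\theta^{-1}(V-A)\theta^{(p)}=V-\theta^{-1}A\theta^{(p)}$. So we may assume that $A$ is the sum of an identity matrix of size $m$ and of nilpotent Jordan blocks. Then $V-A$ is a matrix over $\Fp[[V]]$ whose determinant has valuation $d-m$. Take its Smith normal form.
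\end{proof}

For an $R$-algebra $B$, put $\cK(B)=K(J_B)$ and $\cH(B)=H(J_B)$.

\begin{proposition}\label{kernel}
In the sheared case put $r=d$. In the Witt case assume that $A$ has the same stable rank $m$ at all points of $\Spec R$, and put $r=d-m$. Then the quotient stack $[\cK/\cH]$ is a finite locally free $R$-scheme of degree $p^r$.
\end{proposition}

\begin{proof}
\emph{The sheared case.} For $a\in J_B^d$, let $\gamma_a\in\cK(B)$ have coordinates $(0,[a])$. We claim that $(a,h)\mapsto\gamma_a*h$ is a bijection $J_B^d\times\cH(B)\to\cK(B)$. The quotient is then $\alpha_p^d$.

Every element of $\hat W(J_B)$ has its entries in a nilpotent ideal $\fa\subset J_B$. So it suffices to show that $\fa^d\times H(\fa)\to K(\fa)$ is bijective. Let $\fb$ be the last non-zero power of $\fa$. By induction the claim holds for $\fa/\fb$. We have $\hat W(\fa)\hat W(\fb)=0$, and $[a+a']=[a]+[a']$ when $aa'=0$. Hence the map is equivariant for the homomorphism
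\[
\fb^d\times\hat W(\fb)^n\to\hat W(\fb)^n,\qquad(a',y)\mapsto(0,[a'])-\ell(y),
\]
whose source and target act simply transitively on the fibers of reduction modulo $\fb$. It remains to see that this homomorphism is bijective.

Addition in $\hat W(\fb)$ is componentwise. Let $y_i\in\fb^d$ be the Witt components of $y_-$. By (\ref{ell}) we have to solve
\[
x_0=a'+Ay_0,\qquad x_i=A^{(p^i)}y_i-y_{i-1}\quad(i\geq1).
\]
For a finitely supported sequence $(x_i)$ there is a unique finitely supported solution, found by descending induction on $i$.

\smallskip
\emph{The Witt case.} Let $\Sigma$ be the reduced locally closed $\Fp$-scheme of $d\times d$ matrices of stable rank $m$. We first work over $\Sigma$. For $N\geq r$, let $\Gamma_N$ be the kernel of $V-A$ on $\WF_N^d$. By Lemma \ref{smith} its fibers have order $p^r$, so it is finite locally free. Therefore the image and the cokernel $C_N$ of $V-A$ are finite locally free, and $C_N$ has order $p^r$. The epimorphisms $C_{N+1}\to C_N$ are then isomorphisms. The maps $\Gamma_{N+r}\to\Gamma_N$ vanish on all fibers, so they vanish. In the limit we obtain a sequence
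\[
0\to\WF^d\xrightarrow{V-A}\WF^d\to C_r
\]
which is exact on points with values in any $\Sigma$-scheme.

Return to $R$, and choose $s\geq1$ with $A^{(p^s)}\in\Sigma(R)$. We have $(V-A)V^s=V^s(V-A^{(p^s)})$. So $\ell$ maps $V^s\WF^n$ isomorphically onto the preimage in $\WF^n$ of a finite locally free subgroup $\Lambda\subset\WF^n_{s+r}$ of index $p^{ns+r}$.

Let $\cH^s\subset\cH$ consist of the elements with coordinates in $V^s\WF$. Lemma \ref{coords} (c) applies with $\fn=V^s\WF(B)$. It shows that $\cH^s$ is a central subgroup, and that $\Gamma=\cH/\cH^s$ is isomorphic to $\WF_s^n$ as a scheme. By \ref{linear}, $\cH^s$ acts freely on $\cK$, with quotient $E=\WF^n_{s+r}/\Lambda$. Thus $[\cK/\cH]=[E/\Gamma]$, where $E$ and $\Gamma$ are finite locally free of degrees $p^{ns+r}$ and $p^{ns}$.

Over a geometric point $\kappa$ of $\Spec R$, the scheme $E$ has a single point. Its stabilizer is infinitesimal, and the tangent space of the stabilizer is the kernel of $\ell$ on $W(\epsilon\kappa)^n$, where $\epsilon^2=0$. This kernel is zero by Lemma \ref{smith}. So $\Gamma$ acts freely. By \cite[V, Th\'eor\`eme 4.1]{SGA3}, the fppf quotient $E/\Gamma$ is an affine scheme over which $E$ is a $\Gamma$-torsor. It is therefore finite locally free of degree $p^r$. By Lemma \ref{covers} (c), the quotients used here are also quotients for our topology.
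\end{proof}

\section{Rapoport-Zink spaces}

\subsection{Definitions}

\subsubsection{}\label{defRZ}
Fix a quasi-compact and quasi-separated $W(k_0)$-scheme $S$ and an isodisplay $\N$ over $\bar S$. From now on, test rings are over $S$. In both cases we define $\RZ=\RZ_\N$ as in the introduction. It is a stack, and in the Witt case it is an fpqc stack. By Lemma \ref{homog} (c), parts (a) and (b) of that lemma also hold for $\RZ$.

Suppose that $\N$ is given by an element $b$. On rings of characteristic $p$, the stack $\RZ$ is then associated to the quotient groupoid $\cP(R)$ of the set
\[
\{(U,g)\in G(\bW(R))\times G(\bW(R)[1/p])\mid g^{-1}bF(g)=U\mu^\sigma(p)\}
\]
by the action $(U,g)\cdot h=(h'^{-1}Uh'',gh')$ of $H(R)$. Compare \cite[4.2.3]{BP}.

\subsection{Points with values in perfect rings}

\subsubsection{}
Let $\Gr$ be the Witt vector affine Grassmannian of $G$. We use the following facts from \cite[\S1]{Zhu} and \cite[\S\S5, 8, 9]{BS}.
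\begin{itemize}
\item Points of $\Gr$ over a perfect ring $R$ lift \'etale locally to $G(W(R)[1/p])$. The orbit $\Gr_{\mu^\sigma}$ of $\mu^\sigma(p)$ under the positive loop group is closed, and it is the perfection of a flag variety of $G$.
\item Two lattices $L_1$, $L_2$ in the same $W(R)[1/p]$-module have a relative determinant $\det(L_1:L_2)$. This is a line bundle on $\Spec R$, and it is multiplicative and compatible with base change.
\item $\Gr$ is the union of a sequence of perfections of projective schemes. Fix a closed embedding $G\subset\GL(L_0)$ over $\Z_p$, and let $L$ be the universal lattice. Then $\mathcal L=\det(L_0:L)$ is ample on each member of the sequence.
\end{itemize}

Put $P=\bar S_\perf$. The isodisplay $\N$ defines a twisted form of $\Gr\times P$. Let $X$ be its closed subfunctor which, when $\N$ is given by $b$, consists of the classes of those $g$ for which the class of $g^{-1}bF(g)$ lies in $\Gr_{\mu^\sigma}$. The fibers of $X\to P$ are affine Deligne-Lusztig varieties.

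\begin{proposition}\label{perfect}
The functor $X$ is the union of an increasing sequence of closed subfunctors $X_\lambda$. Each $X_\lambda$ has a relatively ample line bundle, and it is the perfection of a proper $\bar S$-scheme of finite presentation.
\end{proposition}

\begin{proof}
Choose a faithfully flat $P'\to P$, with $P'$ perfect and affine, over which $\N$ is given by some $b$. A prime will denote base change to $P'$. Then $X'$ is the union of a sequence of closed subschemes which are perfectly projective and perfectly finitely presented over $P'$. Call these \emph{standard}. The line bundle $\det(L:bF(L))$ is defined on $X$. On $X'$ it differs from $\mathcal L^{p-1}$ by a line bundle from $P'$, so it is relatively ample on standard subschemes. By \cite[VIII, 7.8]{SGA1}, a closed subset of a standard subscheme descends to a closed subscheme of $X$ if it is stable under the descent datum.

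Let $p_1,p_2:X'\times_XX'\to X'$ be the projections, and let $E_0$ be standard. By quasi-compactness, the stable pro-constructible set $p_2(p_1^{-1}E_0)$ lies in a standard $E_1$. Its closure is stable because $p_1$ and $p_2$ are flat. Doing this twice, we find closed subschemes $C_0\subset C_1$ of $X$ with
\[
E_0\subset C_0'\subset E_1\subset C_1'.
\]
The image of $C_1'-E_1$ in $C_1$ is quasi-compact and disjoint from $C_0$. Remove from $C_1$ a quasi-compact open set which contains this image and is disjoint from $C_0$. The remaining closed subscheme $X_\lambda$ satisfies $E_0\subset X_\lambda'\subset E_1$, and $E_1-X'_\lambda$ is quasi-compact. By descent, $X_\lambda\to P$ is separated, universally closed and perfectly finitely presented.

By \cite[Proposition 3.13]{BS} and a limit argument, $X_\lambda$ is the perfection of a finitely presented scheme $Y$ over some $\bar S^{(i)}$. View $Y$ as an $\bar S$-scheme through the equality of schemes $\bar S^{(i)}=\bar S$. A power of the absolute Frobenius then identifies $Y_\perf$ with $X_\lambda$ over $P$, and $Y$ is proper.
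\end{proof}

\subsection{The Frobenius morphism}

\begin{proposition}\label{colim}
For $pR=0$, the map $(U,g)\mapsto g$ induces an equivalence
\[
\varinjlim_i\RZ(R^{(i)})\xrightarrow{\sim}X(R_\perf).
\]
In particular, $\RZ$ and $X$ agree on perfect rings.
\end{proposition}

\begin{proof}
Both sides are stacks in $R$, and they are fpqc stacks in the Witt case. So we may assume that $\N$ is given by $b$. The left side is then associated to $R\mapsto\varinjlim\cP(R^{(i)})$. It suffices to show, for semiperfect $R$, that $\varinjlim\cP(R^{(i)})\to X(R_\perf)$ is fully faithful and locally surjective.

Let $D$ be as in Lemma \ref{semiperfect}. Since $V=pF^{-1}$ on $D$, the groupoid $\varinjlim\cP(R^{(i)})$ is the set
\[
\{g\in G(D[1/p])\mid g^{-1}bF(g)\in G(D)\mu^\sigma(p)\}\ \big/\ \big(G(D)\cap\mu(p)^{-1}G(D)\mu(p)\big).
\]
The same formula with $\bar D=W(R_\perf)$ in place of $D$ describes $\cP(R_\perf)$. By Lemma \ref{semiperfect} (b) and the smoothness of $G$, the map $G(D[1/p])\to G(\bar D[1/p])$ is surjective, and the preimage of $G(\bar D)$ is $G(D)$. So the two sets agree.

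Suppose that $g$ and $g\gamma$ both satisfy the displayed condition over $\bar D$, with $\gamma\in G(\bar D)$. Then $\mu^\sigma(p)F(\gamma)\mu^\sigma(p)^{-1}\in G(\bar D)$. Hence $\cP(R_\perf)\to X(R_\perf)$ is injective. A point of $X$ is \'etale locally given by some $g$ with $g^{-1}bF(g)=\gamma_1\mu^\sigma(p)\gamma_2$ and $\gamma_1,\gamma_2\in G(\bar D)$. Then $gF^{-1}(\gamma_2)^{-1}$ satisfies the displayed condition.
\end{proof}

\subsubsection{}\label{hyp}
For the rest of this section we make the following assumption. Either we are in the sheared case and $r=d$, or we are in the Witt case, $m$ is constant on $\bar S$, and $r=d-m$.

\begin{proposition}\label{fibers}
Let $pR=0$ and $x\in\RZ(R^{(i)})$. The functor that sends an $R$-algebra $B$ to the fiber of $\RZ(B)\to\RZ(B^{(i)})$ over $x$ is a finite locally free, radicial $R$-scheme of degree $p^{ri}$. The objects of $\RZ(R)$ have no non-trivial automorphisms.
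\end{proposition}

\begin{proof}
By induction we may take $i=1$. The first assertion is local on $R$. So we may assume that $R$ is semiperfect, that $\N$ is banal, and that $x$ lies in $\cP(R^{(1)})$. Now $R^{(1)}=R/J_R$. By Lemmas \ref{small} and \ref{coords}, $x$ lifts to a pair $(U,g)$ over $R$.

Let $B$ be semiperfect. The lifts of the pair $x$ to $B$ are the pairs $(\gamma U,g)$ with $\gamma\in\cK(B)$, and $H(B)\to H(B^{(1)})$ is surjective. So the fiber of $\cP(B)\to\cP(B^{(1)})$ is $[\cK(B)/\cH(B)]$. By Lemma \ref{covers} (a), our functor is the stack $[\cK/\cH]$. Lemma \ref{smith} (a) and Proposition \ref{kernel} show that it is finite locally free of degree $p^r$. It is radicial because it has exactly one point over every perfect $R$-algebra.

By Proposition \ref{colim}, an automorphism over $R$ becomes trivial over some $R^{(i)}$. It is then an automorphism of a point of one of these fibers, so it is trivial.
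\end{proof}

\subsection{Rigidity over valuation rings}

\begin{proposition}\label{rigid}
Let $O$ be a complete valuation ring of rank one over $\bar S$ with algebraically closed fraction field. Let $\varpi\in O$ be a non-zero non-unit. If $x_1,x_2\in\RZ(O)$ agree over $O/\varpi^j$ for all $j$, then $x_1=x_2$.
\end{proposition}

\begin{proof}
By Lemma \ref{covers} (d), the display of $x_1$ is banal, and hence so is $\N_O$. By the same lemma, $\RZ=\cP$ on $O$ and on all $O/\varpi^j$. Write $x_1=(U_1,g_1)$ and $x_2=(U_2,g_2)$. The tower $(O/\varpi^{p^j})_j$ is isomorphic to the Frobenius tower of $O/\varpi$. So Lemma \ref{semiperfect} (a) gives
\begin{equation}\label{limO}
W(O)=\varprojlim_j\bW(O/\varpi^j).
\end{equation}
The isomorphisms $x_1\cong x_2$ over the rings $O/\varpi^j$ are unique, hence compatible. By (\ref{limO}) they come from an element of $H(O)$. After acting by this element, we may assume that $U_1=U_2=U$ and that $\gamma=g_1^{-1}g_2$ maps to $1$ in $G(\bW(O/\varpi)[1/p])$. We have to show that $\gamma=1$.

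With $b_1=U\mu^\sigma(p)$ we have $\gamma=b_1F(\gamma)b_1^{-1}$. So the characteristic polynomial of $\gamma$ on $L_0$ is fixed by $F$ and has coefficients in $\Q_p$. The ring $\bW(O/\varpi)[1/p]$ is non-zero, so this polynomial is that of the identity. Thus $\gamma$ is unipotent. The finite sum $\xi=\log\gamma$ lies in $\fg\otimes W(O)[1/p]$, as one sees over the fraction field of $W(O)$. It satisfies $\xi=\Ad(b_1)F(\xi)$, and it maps to zero over $\bW(O/\varpi)[1/p]$.

Write $\xi=(\xi_+,\xi_-)$ in the basis $(e_j)$, and put $y=p^N(\xi_+,p^{-1}F\xi_-)$. For large $N$, the vector $y$ lies in $W(O)^n$ and maps to zero in $\bW(O/\varpi)^n$. The equation for $\xi$ says that $\ell(y)=0$.

Suppose that $y$ maps to zero in $\bW(O/\varpi^j)^n$ for some $j\geq1$. Its image over $O/\varpi^{j+1}$ then lies in $\bW(\fa)^n$, where $\fa=(\varpi^j)$ has square zero. By \ref{linear}, the element of $H(\fa)$ with these coordinates is an automorphism of $x_1$ over $O/\varpi^{j+1}$. It is trivial by Proposition \ref{fibers}. By induction and (\ref{limO}) we get $y=0$. Hence $\xi=0$ and $\gamma=1$.
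\end{proof}

\section{Representability}

\subsection{Statements}

Recall that $S$ is any quasi-compact and quasi-separated $W(k_0)$-scheme, and that $m(s)$ is the multiplicity of the slope $-1$ in the adjoint isocrystal at $s\in\bar S$.

\begin{theorem}\label{mainW}
Let $\N$ be a $G$-isodisplay over $\bar S$, in the Witt case.

a) If $m$ is locally constant, then the objects of $\RZ_\N$ have no non-trivial automorphisms, and $\RZ_\N$ is smooth ind-projective of relative dimension $d-m$.

b) Suppose that all geometric fibers of $\RZ_\N$ over $\bar S$ are non-empty, and that $m$ is not locally constant. Then $\RZ_\N$ has objects with non-trivial automorphisms. Its functor of isomorphism classes is representable neither by an ind-scheme nor by a formal scheme.
\end{theorem}

\begin{theorem}\label{mainS}
Let $\N$ be a sheared $G$-isodisplay over $\bar S$.

a) The objects of $\RZ_\N$ have no non-trivial automorphisms, and $\RZ_\N$ is smooth ind-projective of relative dimension $d$.

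b) Let $\N_W$ be the associated Witt isodisplay. If $m$ is locally constant, then $\RZ_\N\to\RZ_{\N_W}$ is formally smooth. If $m=0$, it is an isomorphism.
\end{theorem}

\subsection{The proof of representability}\label{ss:proof}

We prove part (a) of both theorems. We may assume \ref{hyp}. Fix $\lambda$, and let $\X\subset\RZ$ consist of the objects over $R$ whose point of $X((R/p)_\perf)$ lies in $X_\lambda$. Let $\bar\X$ be the restriction of $\X$ to rings of characteristic $p$. It is a sheaf of sets by Proposition \ref{fibers}. Open subsets of $X_\lambda$ define open subfunctors of $\X$ and of $\bar\X$.

\smallskip
{\sl Step 1. The functor $\bar\X$ is a colimit of proper, finitely presented $\bar S$-schemes.}

Choose $Y$ proper and finitely presented over $\bar S$ with $Y_\perf=X_\lambda$. By Proposition \ref{colim} and quasi-compactness, the inclusion of $X_\lambda$ comes from a point of $\bar\X(Y^{(i)})$ for some $i$. The fiber of Proposition \ref{fibers} over this point is a finite locally free $Y$-scheme with the same perfection as $Y$, and it maps to $\bar\X$. Replace $Y$ by this fiber. We now have an $\bar S$-morphism $Y\to\bar\X$ which is bijective on perfect rings. Put
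\[
Y_i(R)=Y(R^{(i)})\times_{\bar\X(R^{(i)})}\bar\X(R).
\]
By Proposition \ref{fibers}, $Y_i$ is a finite locally free scheme over the $i$-th Frobenius twist of $Y$ relative to $\bar S$. We have
\[
\varinjlim Y(R^{(i)})=Y(R_\perf)=\varinjlim\bar\X(R^{(i)}).
\]
Therefore $\bar\X(R)=\varinjlim Y_i(R)$ for all $R$ of characteristic $p$.

\smallskip
{\sl Step 2. The diagonal of $\bar\X$ is a finitely presented closed immersion.}

Let $x_1,x_2\in\bar\X(R)$, and lift them to points $(y_1,x_1)$ and $(y_2,x_2)$ of some $Y_i(R)$. Let $I$ be the ideal of the locus $y_1=y_2$, viewed as an ideal of the ring $R=R^{(i)}$. Let $\fa_j\subset R$ be the ideal of the locus where the two points agree in $Y_{i+j}$. All these ideals are finitely generated. For an $R$-algebra $B$, we have $\fa_jB=0$ if and only if $x_1=x_2$ over $B$ and $I^{[p^j]}B=0$. Hence
\[
\fa_j=\fa_{j+1}+I^{[p^j]}.
\]
By Step 1, $x_1=x_2$ over $B$ if and only if $\fa_jB=0$ for some $j$. So we have to show that the sequence $(\fa_j)$ is stationary.

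Suppose that it is not. Lemma \ref{valuation} gives a map $R\to O$, with $O$ and $\varpi$ as in Proposition \ref{rigid}, such that $\fa_jO=\varpi^{p^j}O$ for all $j$. Then $x_1=x_2$ over every $O/\varpi^{p^j}$, but not over $O$. This contradicts Proposition \ref{rigid}.

\smallskip
{\sl Step 3. There is a finitely presented $\bar S$-scheme $Z$ and a finitely presented closed immersion $Z\to\bar\X$ which is bijective on reduced rings.}

For $x\in\bar\X(R)$, Step 2 shows that $Y\times_{\bar\X}\Spec R$ is a finitely presented $R$-scheme. Its perfection is $\Spec R_\perf$. So its structure map is a finite universal homeomorphism, and it is the spectrum of an algebra $R'$ which is finitely presented as an $R$-module. Define
\[
Z(R)=\{x\in\bar\X(R)\mid\Fitt_0(R')=0\}.
\]
The Fitting ideal commutes with base change, and here it is finitely generated and nilpotent. It remains to show that $Z$ is a scheme of finite presentation. This is local on $X_\lambda$. So we may assume that $\bar S$ and $Y$ are affine, and we fix finitely many coordinates $a_\nu$ on $Y$.

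Let $q$ bound the degrees of the fibers of $Y\times_{\bar\X}Y\to Y$. Every geometric point of $\bar\X$ lifts to $Y$. So, for all $R$ and $x$, the module $R'$ is Zariski locally generated by $q$ elements. The functions $a_\nu\otimes1-1\otimes a_\nu$ on $Y\times_{\bar\X}Y$ are nilpotent. So there is an $N$, independent of $R$ and $x$, such that the tautological point $y\in Y(R')$ satisfies
\[
a_\nu(y)^{p^N}\otimes1=1\otimes a_\nu(y)^{p^N}\quad\text{in }R'\otimes_RR'.
\]
Let $\fk=\ker(R\to R')$. By Lemma \ref{uniform} there is an $i$, again independent of $R$ and $x$, with $a_\nu(y)^{p^i}\in R/\fk$ for all $\nu$. This means that the image of $y$ in $Y(R'^{(i)})$ comes from a unique point of $Y((R/\fk)^{(i)})$. The image of that point in $\bar\X$ equals the image of $x$ over $R'^{(i)}$. By Step 2 the same equality holds over the subring $(R/\fk)^{(i)}$.

Now suppose that $x\in Z(R)$. Then $\fk^q\subset\Fitt_0(R')=0$. Choose $j$ with $p^j\geq q$. The map $R^{(i)}\to R^{(i+j)}$ factors through $(R/\fk)^{(i)}$, so we obtain a lift of $x$ to $Y_{i+j}(R)$. This lift is functorial in $(R,x)$. Thus $Z$ is a retract of $Y_{i+j}\times_{\bar\X}Z$, which is a finitely presented closed subscheme of $Y_{i+j}$. A retract of a separated scheme of finite presentation is the equalizer of two endomorphisms, so it is a scheme of finite presentation.

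\smallskip
{\sl Step 4. The stack $\X$ is a formally smooth sheaf of sets.}

Apply the construction of Step 1 to $Z$ in place of $Y$. We obtain finitely presented schemes $Z=Z_0\subset Z_1\subset\cdots$ with union $\bar\X$. If $x\in\bar\X(R)$ and the pullback of $Z$ is defined by $I\subset R$, then the pullback of $Z_i$ is defined by $I^{[p^i]}$. Hence, for $x\in Z_{i-1}(R)$, all lifts of $x$ to square-zero extensions of characteristic $p$ lie in $Z_i$. Put $\Omega_x=x^*\Omega^1_{Z_i/\bar S}$. This module is finitely presented. For an $R$-module $E$, the lifts of $x$ to the trivial square-zero extension $R\oplus E$ form the group $\Hom_R(\Omega_x,E)$.

Let $R'\to R$ be a surjection of test rings whose kernel satisfies $\fa^2=p\fa=0$. Put $\bar R=R/p$, and let $x\in\X(R)$ have reduction $\bar x$. There is an isomorphism
\[
R'\times_RR'\cong R'\times_{\bar R}(\bar R\oplus\fa).
\]
By Lemma \ref{homog} (b), applied as in \ref{defRZ}, the groupoid of lifts of $x$ to $R'$ is either empty or a principal homogeneous set under $\Hom(\Omega_{\bar x},\fa)$. By induction along the powers of $p$, there are no non-trivial automorphisms. By Lemma \ref{homog} (a), lifts exist locally on $R'$. So the lifts form a torsor under a quasi-coherent sheaf on an affine scheme, and such a torsor is trivial. Thus $\X$ is formally smooth. In particular, $\Hom(\Omega_{\bar x},-)$ preserves surjections, so $\Omega_{\bar x}$ is locally free.

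\smallskip
{\sl Step 5. Zariski locally, $\X$ is the completion of a smooth $S$-scheme along $Z$.}

Shrink so that $S$ and $Z$ are affine. Then all $Z_i$ are affine. After shrinking further, choose $t_1,\ldots,t_e\in\varprojlim\mathcal O(Z_i)$ whose differentials form a basis of $\Omega$ along $Z$. By Step 4, the map $t:\bar\X\to\mathbb A^e_{\bar S}$ is formally \'etale. So $Z\to\mathbb A^e_S$ is unramified. By \cite[18.4.7]{EGA}, after shrinking once more, it factors as a closed immersion $Z\to T$ followed by an \'etale map $T\to\mathbb A^e_S$, with $T=\Spec C$. Let $\fb\subset C$ be the ideal of $Z$. It is finitely generated and contains $p$. Let $\hat T$ be the completion of $T$ along $Z$.

Both $\bar\X$ and $\hat T\otimes\Fp$ are formally \'etale over $\mathbb A^e_{\bar S}$, and every point of either functor lies in $Z$ modulo a nilpotent ideal. Unique lifting therefore gives mutually inverse maps between them. Comparing the degrees of the fibers of Frobenius with Proposition \ref{fibers}, we find that $e=r$.

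We extend this isomorphism to a map $\hat T\to\X$. Suppose that a suitable point has been found over $C/\fb^j$. By Lemma \ref{homog} (b), it glues with the given point over $C/(\fb^{j+1},p)$ to a point over
\[
C/\fb^j\times_{C/(\fb^j,p)}C/(\fb^{j+1},p).
\]
The ring $C/\fb^{j+1}$ is a thickening of this ring, so the point lifts to it by Step 4. The resulting map $\hat T\to\X$ is bijective on rings of characteristic $p$. For $R'\to R$ as in Step 4, it induces maps of torsors under the same group on the sets of lifts. So it is bijective on all test rings.

\smallskip
{\sl Step 6. Conclusion.}

By Step 5, $\X$ is the union of the infinitesimal neighborhoods of $Z$, and these are schemes of finite presentation over $S$. They are proper because $Z_\perf=X_\lambda$. A $p$-power of the ample line bundle on $X_\lambda$ descends to a relatively ample line bundle on $Z$. A further $p$-power extends to any given neighborhood, because the obstruction groups are killed by powers of $p$.

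Now let $\lambda$ vary. Each neighborhood for $\lambda$ is contained in a neighborhood for $\lambda+1$. The inclusion is a proper monomorphism, so it is a closed immersion. Every point of $\RZ$ lies in one of these schemes. A cofinal sequence of them satisfies Definition \ref{def:sip}. This proves part (a) of Theorems \ref{mainW} and \ref{mainS}. \qed

\subsection{The converse and the comparison}

\begin{proof}[Proof of Theorem \ref{mainW} (b)]
Propositions \ref{perfect} and \ref{colim} did not use \ref{hyp}. The images of the $X_\lambda$ in $\bar S$ are constructible, and they cover $\bar S$. The constructible topology is compact, so some $X_\lambda\to\bar S$ is surjective. This map is also closed, so $m$ is not locally constant on $X_\lambda$. By Lemma \ref{smith} (a), the sets $\{m\geq j\}$ are quasi-compact and open in $X_\lambda$. One of them is not closed, and so it is not stable under specialization. We obtain a valuation ring $O$, with algebraically closed fraction field $K$ and residue field $\kappa$, and a point $x=(U,g)\in\RZ(O)$ with $m(K)>m(\kappa)$.

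For an $O$-module $E$, regard $E$ as an ideal of $O\oplus E$, and put
\[
\mathcal T(E)=\operatorname{coker}\big(\ell:W(E)^n\to W(E)^n\big).
\]
The point $x$ has no automorphisms over the perfect ring $O$. So, by \ref{linear}, $\mathcal T(E)$ is the set of isomorphism classes of banal lifts of $x$ to $O\oplus E$. The functor $W(E)=\prod_{i\geq0}E$ is exact, so $\mathcal T$ is right exact. We give $\mathcal T(E)$ the $O$-module structure induced by functoriality in $E$. By Lemma \ref{smith},
\[
\dim_K\mathcal T(K)=d-m(K)<d-m(\kappa)=\dim_\kappa\mathcal T(\kappa).
\]
Lift a basis of $\mathcal T(\kappa)$ to $\mathcal T(O)$. The images of the lifts in $\mathcal T(K)$ satisfy a linear relation with coefficients in $O$, one of which is a unit. The corresponding linear combination is a non-zero element of the kernel of $\mathcal T(O)\to\mathcal T(K)$.

So there are two non-isomorphic lifts of $x$ to $O[\epsilon]$ which become isomorphic over $K[\epsilon]$. This is impossible for an ind-scheme or a formal scheme. Indeed, $O[\epsilon]$ is local, so both points would factor through one affine subscheme, and $O[\epsilon]\to K[\epsilon]$ is injective. Finally, the snake lemma shows that $\ell$ has a non-zero kernel on $W(K/O)^n$. So $x$ has a non-trivial automorphism over $O\oplus K/O$.
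\end{proof}

\begin{proof}[Proof of Theorem \ref{mainS} (b)]
Consider the tangent spaces at a geometric point $\kappa$. The tangent space of $\RZ_\N$ is the cokernel of $\ell$ on $\hat W(\epsilon\kappa)^n$, by the proof of Proposition \ref{kernel}. That of $\RZ_{\N_W}$ is the cokernel of $\ell$ on $W(\epsilon\kappa)^n$, because Witt displays over $\kappa[\epsilon]$ are banal. By Lemma \ref{smith}, the second cokernel is a quotient of some $\WF_N^n(\kappa[\epsilon])$. So the map of tangent spaces is surjective. The modules $\Omega_x$ of Step 4 are locally free, so the map is also surjective on all the torsors of lifts considered there. This proves formal smoothness.

If $m=0$, the two ranks agree and the map is formally \'etale. On the fibers of Proposition \ref{fibers} it is finite, unramified and radicial, so it is a closed immersion. These fibers are locally free of the same degree, so it is an isomorphism on them. This says that, for $pR=0$,
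\[
\RZ_\N(R)=\RZ_{\N_W}(R)\times_{\RZ_{\N_W}(R^{(i)})}\RZ_\N(R^{(i)}).
\]
Passing to the colimit and using Proposition \ref{colim}, we see that the map is bijective in characteristic $p$. Being formally \'etale, it is bijective on all test rings.
\end{proof}

\subsection{Consequences}

The first consequence is the analogue for $G$ of \cite[Proposition 2.9]{RZ}. Its uniqueness statement was proved for adjoint nilpotent displays over almost Frobenius separated rings in \cite[\S3.6]{BP}. For constant framing objects, the absence of automorphisms over all rings is an unpublished result of B\"ultel, as reported in \cite{Bartling}.

\begin{corollary}\label{corlocus}
Let $\B'$ be the stack of adjoint nilpotent $(G,\mu)$-displays, or the stack of all sheared $(G,\mu)$-displays.

a) Let $\rho$ be a quasi-isogeny between two objects of $\B'(R)$. There is a finitely generated ideal $I\subset R$ such that $\rho$ is induced by an isomorphism over an $R$-algebra $B$ if and only if $IB=0$. This isomorphism is unique.

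b) Consider the Hecke groupoid of triples $(\D_1,\D_2,\rho:\D_1[1/p]\xrightarrow{\sim}\D_2[1/p])$ with $\D_1,\D_2$ in $\B'$. After base change to any test ring, each of its two projections to $\B'$ is smooth ind-projective of relative dimension $d$.
\end{corollary}

\begin{proof}
Adjoint nilpotence means that $m=0$. Part (b) is the case $\N=\D_2[1/p]$ of the theorems. The locus in (a) is the equalizer of the sections $(\D_1,\rho)$ and $(\D_2,\mathrm{id})$ of $\RZ_\N$. Both sections factor through a separated subscheme of finite presentation.
\end{proof}

\begin{corollary}\label{corconst}
Let $k=\bar k_0$ and $b\in G(W(k))\mu^\sigma(p)$. Let $m$ be the multiplicity of the slope $-1$ of $\Ad(b)$. On all $p$-nilpotent $W(k)$-algebras, the functor ${\rm RZ}_{G,\mu,b}$ of \cite{BP} is represented by a formal scheme which is locally formally of finite type and formally smooth of relative dimension $d-m$ over $W(k)$. In particular, \cite[Conjecture 4.2.1]{BP} holds.
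\end{corollary}

\begin{proof}
Take $S=\Spec W(k)$, and let $\N$ be given by $b$. By \cite{HV}, the affine Deligne-Lusztig variety $X$ is a perfect scheme which is locally perfectly of finite type. Each quasi-compact open subset of $X$ lies in some $X_\lambda$. The corresponding open subfunctor of $\RZ$ is open in $\X$. By Step 5 of \S\ref{ss:proof}, it is Zariski locally the completion of a smooth $W(k)$-scheme of relative dimension $d-m$ along a closed subscheme of its special fiber.
\end{proof}

\appendix
\setcounter{subsubsection}{0}

\section{Two lemmas on rings of characteristic $p$}

\begin{lemma}\label{uniform}
For every $q\geq1$ there is an integer $N$ with the following property. Let $R\subset R'$ be $\Fp$-algebras such that the $R$-module $R'$ is Zariski locally generated by $q$ elements. If $a\in R'$ satisfies $a\otimes1=1\otimes a$ in $R'\otimes_RR'$, then $a^{p^N}\in R$.
\end{lemma}

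\begin{proof}
The conclusion is local on $R$, so we may assume that $R'=R^q/E$ as a module. First consider a single triple $(R,R',a)$. The map $\Spec R'\to\Spec R$ is finite and surjective, so it is a v-cover. The structure sheaf is a v-sheaf on perfect schemes \cite[Theorem 4.1]{BS}. Hence the image of $a$ in $R'_\perf$ lies in $R_\perf$, and $a^{p^N}\in R$ for some $N$.

Now suppose that for each $N$ there is a triple $(R_N,R'_N,a_N)$, with $R_N'=R_N^q/E_N$, for which $a_N^{p^N}\notin R_N$. Let $R$, $R'$, $E$ and $a$ be the products of these data. Then $R'=R^q/E$. The module $R'\otimes_RR'$ is the quotient of the module of $q\times q$ matrices over $R$ by the sum of two submodules: the matrices with rows in $E$, and the matrices with columns in $E$. This description commutes with products. So $a\otimes1=1\otimes a$, and by the first paragraph $a^{p^N}\in R$ for some $N$. The $N$-th component gives a contradiction.
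\end{proof}

\begin{lemma}\label{valuation}
Let $R$ be an $\Fp$-algebra and $I\subset R$ a finitely generated ideal. Let $\fa_j$, $j\geq0$, be ideals with $\fa_j=\fa_{j+1}+I^{[p^j]}$. Suppose that the sequence $(\fa_j)$ is not stationary. Then there are a complete valuation ring $O$ of rank one with algebraically closed fraction field, a non-zero non-unit $\varpi\in O$, and a map $R\to O$ with $\fa_jO=\varpi^{p^j}O$ for all $j$.
\end{lemma}

\begin{proof}
Put $C=\varprojlim R/\fa_j$. The ideals $I^{[p^j]}$ are cofinal with the powers of $I$. Since $I$ is finitely generated, $C$ is $I$-adically complete and $C/I^{[p^j]}C=R/\fa_j$ \cite[Tag 09B8]{St}. By assumption, $IC$ is not nilpotent. Choose a prime $\mathfrak q\subset C$ which does not contain $IC$, and a maximal ideal $\mathfrak m\supset\mathfrak q$. Completeness gives $IC\subset\mathfrak m$.

Let $O_0$ be a valuation ring dominating $(C/\mathfrak q)_{\mathfrak m}$. Then $IO_0=\varpi O_0$ for a non-zero non-unit $\varpi$. Divide $O_0$ by $\bigcap_j\varpi^jO_0$, and localize at the radical of $\varpi$. This gives a valuation ring of rank one in which $\varpi$ is still a non-zero non-unit. Let $O$ be the valuation ring of a completed algebraic closure of its fraction field. Since $\fa_jC=I^{[p^j]}C$, we have $\fa_jO=\varpi^{p^j}O$.
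\end{proof}

\end{document}
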